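\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\allowdisplaybreaks

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\theoremstyle{definition}
\newtheorem{defe}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand\R{\mathbb{R}}
\newcommand\cF{\mathcal{F}}
\newcommand\E{\operatorname{E}}
\newcommand\prob{\operatorname{P}}
\newcommand\Err{\operatorname{Err}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\Lip{\operatorname{Lip}}
\newcommand\Db{\overline{D}}
\newcommand\nn{\mathbf{n}}
\newcommand\eps{\varepsilon}

\title{Reflected backward stochastic differential equations in non-convex domains and Darling's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that a backward stochastic differential equation (BSDE) with Lipschitz generator, normally reflected in a bounded star-shaped $C^{1,1}$ domain of any dimension, is solvable for every terminal value in the closure of the domain. No smallness or Markov assumption is made. The theorem allows the quadratic term of a connection, and it proves Darling's conjecture on martingales with prescribed limit in a strictly doubly convex set. We also give a $C^{1,1}$ domain of $\R^3$, homeomorphic to a ball, in which existence fails. The solution is adapted to the Brownian filtration. It is built forward in time, each step ending in the support of a Young measure limit of stopped approximate solutions.
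\end{abstract}

\section{Introduction}

\paragraph{Aim of the paper}
Let $W$ be a Brownian motion in $\R^m$, let $D\subset\R^d$ be a bounded domain with outward unit normal $\nn$, and let $\xi$ be a $\Db$-valued functional of $(W_t)_{t\le T}$. We look for a $\Db$-valued process $Y$, adapted to $W$, such that
\begin{equation}\label{eq:main}
Y_t=\xi+\int_t^T\Bigl(g_s(Y_s,Z_s)+\tfrac12\Gamma(Y_s)[Z_s]\Bigr)ds
-\int_t^T\nn(Y_s)\,dk_s-\int_t^TZ_s\,dW_s .
\end{equation}
Here $g$ is a random Lipschitz generator, $\Gamma(y)[z]$ is the quadratic term defined by a connection, and $k$ increases only when $Y\in\partial D$.

Theorem \ref{theo:main} solves \eqref{eq:main} for every $\xi$, provided that any two points of $\Db$ are joined by a geodesic and that $\Db$ carries a strictly convex function with nonnegative outward derivative. It answers two existence questions.
\begin{itemize}
\item For $\Gamma=0$, reflected BSDEs are solvable in all bounded star-shaped or weakly star-shaped $C^{1,1}$ domains (Corollary \ref{cor:star}).
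\item For $g=0$, every random variable in a compact strictly doubly convex set is the terminal value of a $\Gamma$-martingale in that set (Corollary \ref{cor:darling}). Bounded random variables in a complete noncompact manifold of positive curvature are likewise terminal values of bounded martingales (Corollary \ref{cor:curv}).
\end{itemize}
Some geometric assumption is necessary: Theorem \ref{theo:counter} gives a contractible domain and a bounded generator, independent of $(y,z)$, for which there is no solution.

\paragraph{Historical comments}
Reflected BSDEs in convex domains were solved by A.~Gegout-Petit and E.~Pardoux \cite{GP}. In a non-convex domain the reflection must also compensate the quadratic variation of $Y$, so the equation behaves like a quadratic system. J.-F.~Chassagneux, S.~Nadtochiy and A.~Richou \cite{CNR} treated smooth weakly star-shaped domains, either under a smallness condition or in a Markovian setting. With M.~Arnaudon \cite{ACNR}, they later obtained existence and uniqueness in simply connected planar domains, which are CAT(0) spaces. That result allows corners and is not contained in ours. For $d\ge3$ and general data, existence remained open even in star-shaped domains.

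Martingales with prescribed limit on manifolds were constructed by W.~Kendall \cite{Ke}, J.~Picard \cite{Pi}, R.~Darling \cite{Da} and M.~Arnaudon \cite{Ar}; see F.~Blache \cite{Bl} for equations with drift. For general terminal values these works rely on \emph{convex geometry}, that is, on a nonnegative convex function on the product manifold which vanishes exactly on the diagonal. Darling conjectured that a doubly convex function on the manifold itself suffices for existence \cite[Conjecture 7.2]{Da}. H.~Xing and G.~\v{Z}itkovi\'c \cite{XZ} treated the case where $\xi$ is a H\"older function of $W_T$. We follow their formulation of the conjecture, in which the geodesic convexity is strict. J.~Harter and A.~Richou \cite{HR} treated general $\xi$ under a quantitative smallness condition.

Our starting point is the method of N.~Bouchemella and P.~Raynaud de Fitte \cite{BR}. Their approximate solutions, defined with a small time shift, need not converge in probability, but they have a limit as Young measures, and this limit is still non-anticipative. They use it as the law of a weak solution, which contains a martingale orthogonal to $W$. We use its \emph{support}, as a random set of positions from which $\xi$ can still be approximately reached. A small time shift then lets us draw from $W$ itself the randomness that the orthogonal martingale would carry. Limits of stopping times in this sense go back to Baxter and Chacon \cite{BC}. We also use the backward recursions along geodesics of \cite{Ke,Pi}, and Kobylanski's passage from weak to strong convergence \cite{Ko}.

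\paragraph{Organization of the paper}
Section \ref{sect:setting} contains the hypotheses and the notion of approximate solution. Section \ref{sect:construction} proves the main result. We first solve the equation near a given solution (Subsection \ref{sub:local}) and produce global approximate solutions (Subsection \ref{sub:approx}). We then study their limits (Subsection \ref{sub:young}) and the time shift (Subsection \ref{sub:advance}). These tools prolong a partial solution (Subsection \ref{sub:step}), and an iteration ends the proof (Subsection \ref{sub:proof}). The corollaries are in Section \ref{sect:cor} and the counterexample is in Section \ref{sect:counter}.

\section{General setting, exact and approximate solutions}\label{sect:setting}

\subsection{Generalities}

\paragraph{Notations and hypotheses}
We work on the Wiener space $\Omega$ of paths $[0,\infty)\to\R^m$, with the augmented filtration $(\cF_t)$. All martingales are continuous, and every positive stopping time is an increasing limit of strictly smaller ones. If $F(\omega,x)$ is bounded and $1$-Lipschitz in a Euclidean parameter $x$, then $H(t,x)=\E(F(x)\,|\,\cF_t)$ has a jointly continuous version, obtained by extension from a countable dense set of parameters. This version satisfies
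\begin{equation}\label{eq:field}
H(S,\zeta)=\E(F(\zeta)\,|\,\cF_S)
\end{equation}
for bounded stopping times $S$ and $\cF_S$-measurable $\zeta$.

The set $D\subset\R^d$ is bounded, open and connected, with $C^{1,1}$ boundary, and $\xi$ is $\cF_T$-measurable with values in $\Db$. Each $\Gamma(y)$ is a symmetric bilinear map $\R^d\times\R^d\to\R^d$. For $z\in\R^{d\times m}$ with columns $z^i$, and for $\psi\in C^2(\R^d)$, we set
$$\Gamma(y)[z]=\sum_i\Gamma(y)(z^i,z^i),\qquad
\Hess\psi(u,u)=D^2\psi(u,u)-\nabla\psi\cdot\Gamma(u,u).$$
A \emph{geodesic} is a curve $\gamma:[0,1]\to\Db$ of class $C^{1,1}$ such that $\gamma''+\Gamma(\gamma)(\gamma',\gamma')=\lambda\,\nn(\gamma)$ a.e., where $\lambda\ge0$, and $\lambda=0$ when $\gamma\in D$. Our hypotheses are the following.
\begin{itemize}
\item[$(H_1)$] $\Gamma$ is bounded and Lipschitz on $\R^d$. The generator $g$ is progressively measurable, $L$-Lipschitz in $(y,z)$, and $\E\int_0^T|g_t(0,0)|\,dt<\infty$.
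\item[$(H_2)$] There is $\psi\in C^2(\R^d)$ such that $\Hess\psi$ is positive definite on $\Db$ and $\nabla\psi\cdot\nn\ge0$ on $\partial D$.
\item[$(H_3)$] Any two points of $\Db$ are joined by a geodesic.
\end{itemize}
Only the values on $\Db$ matter, so a locally Lipschitz $\Gamma$ is also allowed. We set $g_t=0$ for $t>T$. The letter $C$ denotes constants depending only on $D,\Gamma,L,\psi$ and the dimensions.

\begin{defe}
A \emph{solution} is a progressively measurable triplet $(Y,Z,k)$ satisfying \eqref{eq:main}, where $Y$ is continuous and $\Db$-valued, $\int_0^T|Z|^2dt<\infty$ a.s., and $k$ is continuous and nondecreasing, with $k_0=0$ and $\int_0^T\mathbf 1_D(Y)\,dk=0$.
\end{defe}

\begin{rem}\label{rem:loop}
These hypotheses give neither uniqueness nor compactness of the set of solutions. Let $D$ be a large disc centred at $0$, $g=0$, $\psi(y)=|y|^2$ and $\Gamma(y)(u,u)=|u|^2y/(1+|y|^2)$. This is the Levi-Civita connection of a paraboloid, on which there is a geodesic loop $\gamma$ \cite[Section 4-4]{dC}. Let $p^n$ be a martingale equal to $1/2$ until time $T-1/n$ and ending in $\{0,1\}$. Each $\gamma(p^n)$ solves \eqref{eq:main} with the constant terminal value $\xi=\gamma(0)$, but the limit equals $\gamma(1/2)\ne\xi$ on $[0,T)$. Thus even a pointwise limit of exact solutions with bounded energy need not be a solution.
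\end{rem}

\subsection{Paths and viable pairs}

Fix $\delta:\R^d\to\R$ with bounded Lipschitz gradient, negative in $D$, positive outside $\Db$, and equal to the signed distance within distance $r_0\le 1$ of $\partial D$. Let $D^1$ be the set of points within distance $1$ of $\Db$. For an $L$-Lipschitz function $G(y,z)$ and $\alpha\in[0,1]$, set
\begin{gather*}
\|G\|=\sup_{y\in\Db,\,z}\frac{|G(y,z)|}{1+|z|^2},\\
b^G(y,z,\alpha)=-G(y,z)-\tfrac12\Gamma(y)[z]+\kappa\alpha\bigl(1+\|G\|+|z|^2\bigr)\nabla\delta(y).
\end{gather*}
Such functions form a separable set for $\|\cdot\|$. The constant $\kappa$ is chosen so that, for all $G$, $z$ and $y\in D^1$,
\begin{equation}\label{eq:kappa}
\kappa(1+\|G\|+|z|^2)\ge|G(y,z)|+(\sup|\Gamma|+\Lip\nabla\delta)|z|^2 .
\end{equation}
We write $b_t=b^{g_t}$, $a_t=1+\|g_t\|$ and $A_t=\int_0^ta_s\,ds$. Then $\E A_T<\infty$ and $|b_t|\le C(a_t+|z|^2)$ on $D^1$. Separating the cases $|z|\le K$ and $|z|>K$ gives, for $y\in\Db$ and $K\ge1$,
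\begin{equation}\label{eq:GG}
|b^G-b^{G'}|(y,z,\alpha)\le CK^2\|G-G'\|+C|z|^2/K .
\end{equation}

\begin{defe}
Let $\sigma\le\tau\le T$ be stopping times. A \emph{path} on $[\sigma,\tau]$ is an adapted c\`adl\`ag $\Db$-valued process
$$X_t=X_\sigma+\int_\sigma^tb_s(X_s,Z_s,\alpha_s)\,ds+\int_\sigma^tZ_s\,dW_s+R_t,$$
where $Z$ and $\alpha$ are progressively measurable, $\int_\sigma^\tau|Z|^2ds<\infty$, $0\le\alpha\le1$, $\alpha\,\delta(X)=0$, and $R$ has finite variation. The \emph{error} $\Err(X)$ is the total variation of $R$. The path is \emph{exact} if $R=0$. If $\sigma=0$, its \emph{clock} is
$$\Theta^X_t=\int_0^{t\wedge\tau}(a_s+|Z_s|^2)\,ds.$$
\end{defe}

An exact path on $[0,T]$ ending at $\xi$ is a solution, with $dk=\kappa\alpha(a+|Z|^2)dt$. After time $\tau$ we keep $X$ constant and set $Z=0$, $\alpha=0$. If $X$ is regarded in this way as a path on a longer interval $[\sigma,\tau']$, its error grows by at most $A_{\tau'}-A_\tau$.

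\begin{lem}\label{lem:energy}
Every path satisfies $\E\int_\sigma^\tau|Z|^2dt\le C(1+\E A_T+\E\Err(X))$. In particular, there is $M<\infty$ such that $\E\Theta^Y_\tau\le M$ for all exact paths $Y$ on $[0,\tau]$.
\end{lem}
\begin{proof}
Apply It\^o's formula to the bounded process $\psi(X)$ and localize. By $(H_2)$ the drift is at least $c|Z|^2-C(a+|Z|)$ with $c>0$. The terms due to $R$, jumps included, are bounded by $C\Err(X)$.
\end{proof}

\begin{defe}
A \emph{pair} $(\tau,\eta)$ consists of a stopping time $\tau\le T$ and an $\cF_\tau$-measurable $\eta\in\Db$. It is \emph{viable} if there are paths $X^n$ on intervals $[\tau_n,T]$ such that $X^n_T=\xi$, $\E\Err(X^n)\to0$, and $(\tau_n,X^n_{\tau_n})\to(\tau,\eta)$ in probability.
\end{defe}

\begin{lem}\label{lem:concat}
Let $Y$ be an exact path on $[0,\tau]$ such that $(\tau,Y_\tau)$ is viable. Then the paths $X^n$ above can be taken on $[0,T]$, with $X^n=Y$ on $[0,\tau_n)$. Moreover $(\sigma,Y_\sigma)$ is viable for every stopping time $\sigma\le\tau$.
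\end{lem}
\begin{proof}
Setting $X^n=Y$ before $\tau_n$ adds at most $(A_{\tau_n}-A_\tau)^++|X^n_{\tau_n}-Y_{\tau_n}|$ to the error, and this tends to $0$ in $L^1$. For the second assertion, restrict $X^n$ to $[\sigma\wedge\tau_n,T]$.
\end{proof}

\section{Construction of a solution}\label{sect:construction}

\begin{theo}\label{theo:main}
Under $(H_1)$, $(H_2)$ and $(H_3)$, Equation \eqref{eq:main} has a solution such that $k$ is absolutely continuous and $\E\bigl(\int_0^T|Z_t|^2dt+k_T\bigr)<\infty$.
\end{theo}

The proof fills this section. In view of Remark \ref{rem:loop}, we do not try to make the approximate solutions converge. We use them to prolong an exact path with viable endpoint, at the price of an arbitrarily small change of its past.

\subsection{Local existence and stability results}\label{sub:local}

Set $e(y,\alpha)=\delta(y)^+-\alpha\delta(y)\ge0$. This quantity vanishes along paths.

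\begin{lem}\label{lem:mono}
There is $C_0$, depending only on $D,\Gamma,L$, with the following property. Let $y,y'\in D^1$, $b=b_t(y,z,\alpha)$, $b'=b_t(y',z',\alpha')$, $\vartheta=a_t+|z|^2+|z'|^2$ and $e=e(y,\alpha)+e(y',\alpha')$. Then
\begin{equation}\label{eq:mono}
2(y-y')\cdot(b-b')\ge-\tfrac1{24}|z-z'|^2-C_0\vartheta\bigl(|y-y'|^2+e\bigr).
\end{equation}
\end{lem}
\begin{proof}
By Taylor's formula,
$$(y-y')\cdot\bigl(\alpha\nabla\delta(y)-\alpha'\nabla\delta(y')\bigr)\ge(\alpha-\alpha')(\delta(y)-\delta(y'))-C|y-y'|^2,$$
and the first term on the right is at least $-e$. All the other terms of $b-b'$ are bounded by $C\vartheta|y-y'|+C\vartheta^{1/2}|z-z'|$. Young's inequality gives \eqref{eq:mono}.
\end{proof}

Fix $r\in(0,r_0/2]$ with $C_0r^2\le1/64$. Since $\vartheta\le3(a_t+|z'|^2)+2|z-z'|^2$, we obtain for $|y-y'|\le2r$
\begin{equation}\label{eq:mono2}
2(y-y')\cdot(b-b')\ge-\tfrac16|z-z'|^2-3C_0(a_t+|z'|^2)|y-y'|^2-C_0\vartheta e .
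\end{equation}

\begin{prop}\label{prop:tube}
For each $N\ge1$ there is $\rho_N\in(0,1]$, depending only on $N,D,\Gamma,L$, with the following property. Let $Y$ be an exact path on $[0,\tau]$, with integrand $Z$, such that $\Theta^Y_\tau\le N$ a.s. Let $(S,\eta)$ be a pair such that, a.s.,
\begin{equation}\label{eq:near}
S\ge\tau,\qquad A_S-A_\tau\le\rho_N,\qquad|\eta-Y_\tau|\le\rho_N .
\end{equation}
Then there is an exact path $Y'$ on $[0,S]$, with integrand $Z+U$, such that
\begin{equation}\label{eq:tube}
Y'_S=\eta,\qquad|Y'-Y|\le r,\qquad\E\exp\Bigl(24C_0\int_0^S|U|^2dt\Bigr)\le2 .
\end{equation}
\end{prop}
\begin{proof}
Put $\theta_t=a_t+|Z_t|^2$, so that $\int_0^S\theta\,dt\le N+1$.

\emph{Step 1: penalization.} Let $\pi_j$ be the projection onto the ball of radius $j$ in $\R^{d\times m}$, and let $\beta_j=\min(1,j\delta^+)$. Let $\chi:\R^d\to[0,1]$ be Lipschitz, with $\chi(x)=1$ for $|x|\le r$ and $\chi(x)=0$ for $|x|\ge2r$. On $[0,S]$, consider the BSDE with terminal value $\Delta_S=\eta-Y_\tau$ and
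\begin{multline*}
d\Delta=\chi(\Delta)\Bigl(b_t\bigl(Y+\Delta,Z+\pi_jU,\beta_j(Y+\Delta)\bigr)\\
-\mathbf 1_{t\le\tau}\,b_t(Y,Z,\alpha)\Bigr)dt+U\,dW .
\end{multline*}
Its drift is bounded by $C_j\theta_t$ and is Lipschitz in $(\Delta,U)$ with constants $C_j\theta_t$ and $C_j\theta_t^{1/2}$. Since $\int\theta$ is bounded, the usual contraction argument with a weight $\exp(c\int\theta)$, $c$ large, gives a square integrable solution $(\Delta^j,U^j)$; see \cite{EH}.

We have $e(y,\beta_j(y))\le1/j$, and $|b_t(Y,0,0)|\le a_t$ after $\tau$. So for large $j$, \eqref{eq:mono2} shows that the drift of $|\Delta^j|^2$ is at least
$$\tfrac12|U^j|^2-3C_0\theta|\Delta^j|^2-3C_0\theta/j-4r\,a\,\mathbf 1_{t>\tau}.$$
With the weight $\exp(3C_0\int\theta)$ this gives, for all stopping times $\sigma\le S$,
$$|\Delta^j_\sigma|^2+\E\Bigl(\int_\sigma^S|U^j|^2dt\Bigm|\cF_\sigma\Bigr)\le C_N(\rho_N+1/j),$$
where $C_N$ depends only on $N$ and $C_0$. Choose $\rho_N$ so that the right side is at most $\min(r^2,1/(48C_0))$ for large $j$. Then $\chi(\Delta^j)=1$. Along a subsequence, $U^j$ converges weakly in $L^2$ to some $U$, which satisfies the same conditional bound. The John--Nirenberg inequality \cite[Theorem 2.2]{Ka} gives the exponential estimate in \eqref{eq:tube}, for $U$ and for each $U^j$.

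\emph{Step 2: strong convergence.} Let $\hat\theta=\theta+|U|^2$ and $w_t=\exp(6C_0\int_0^t\hat\theta\,ds)$. Then $w_S\in L^4$. Hence $(U^j)$ is bounded, and converges weakly to $U$, for the norm $\|V\|_w^2=\E\int_0^Sw|V|^2dt$. Put $u_j=|U^j-U|$. We may assume that $\|u_j\|_w^2\to\ell$.

We apply \eqref{eq:mono} to the solutions of indices $j$ and $l$. For them,
$$\vartheta\le6\hat\theta+3u_j^2+3u_l^2,\qquad|z-z'|^2\le3\bigl(u_j^2+u_l^2+|\pi_jU-\pi_lU|^2\bigr),$$
and $e\le1/j+1/l$. Since $1/8+12C_0r^2<1/2$, It\^o's formula for $w|\Delta^j-\Delta^l|^2$ yields
$$\|U^j-U^l\|_w^2\le\tfrac12\bigl(\|u_j\|_w^2+\|u_l\|_w^2\bigr)+o(1)\qquad(j,l\to\infty).$$
Let $l\to\infty$ and then $j\to\infty$. By weak convergence the left side tends to $2\ell$, so $\ell=0$. The same It\^o formula now shows that $\Delta^j$ converges uniformly in probability to some $\Delta$.

\emph{Step 3: the constraint.} Let $Y'=Y+\Delta$, and let $\alpha'$ be a weak-$*$ limit point of $\beta_j(Y+\Delta^j)$. The functions $b_t$ and $e$ are affine in $\alpha$, and $\pi_jU^j\to U$ in $L^2$. Therefore
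$$dY'=b_t(Y',Z+U,\alpha')\,dt+(Z+U)\,dW,\qquad e(Y',\alpha')=0 .$$
By mollification of $\delta$, the finite variation part of $\delta(Y')$ dominates
$$\bigl(\nabla\delta(Y')\cdot b_t(Y',Z+U,\alpha')-\Lip(\nabla\delta)|Z+U|^2\bigr)dt.$$
Where $\delta(Y')>0$ we have $\alpha'=1$ and $|\nabla\delta(Y')|=1$, so this expression is nonnegative by \eqref{eq:kappa}. Thus $(\delta(Y')^+)^3$ is a bounded submartingale which vanishes at time $S$. Hence $Y'\in\Db$, and then $\alpha'\delta(Y')=0$.
\end{proof}

\begin{lem}\label{lem:stab}
Let $Y$ be as in Proposition \ref{prop:tube}, let $(S^j,\eta^j)$ satisfy \eqref{eq:near}, and let $Y^j$ be the corresponding exact paths. Let $X^j$ be paths on $[0,\sigma^j]$ such that $\prob(\sup|X^j-Y|>r)\to0$ and
$$\Err(X^j)+|\sigma^j-S^j|+|X^j_{\sigma^j}-\eta^j|\to0\quad\text{in probability.}$$
Then $X^j-Y^j$ and $\Theta^{X^j}-\Theta^{Y^j}$ tend to $0$ uniformly in probability.
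\end{lem}
\begin{proof}
Stop $X^j$ as soon as $|X^j-Y|>r$, or its accumulated error exceeds $1$, or $A_t>N+2$, and suppress its jump at that time. This changes $X^j$ on an event of vanishing probability. As $X^j_0$ is deterministic, we now have $|X^j-Y^j|\le2r$ everywhere for large $j$.

Regard both processes as paths up to $\bar\sigma=\sigma^j\vee S^j$. Let $x$ be their difference and $V$ the difference of their integrands. Define $w$ as in Step 2 above, with the process $U$ belonging to $Y^j$. By \eqref{eq:tube}, $w_{\bar\sigma}$ is bounded in $L^4$ uniformly in $j$. By \eqref{eq:mono2} and It\^o's formula,
$$w_t|x_t|^2+\tfrac12\int_t^{\bar\sigma}w|V|^2ds\le Cw_{\bar\sigma}E_j-2\int_t^{\bar\sigma}w\,x\cdot V\,dW,$$
where $E_j=|x_{\bar\sigma}|+\Err(X^j)+|A_{\sigma^j}-A_{S^j}|$ is uniformly bounded and tends to $0$ in probability. Localizing and taking expectations gives $\E\int w|V|^2ds\to0$. The stochastic integral then tends to $0$ uniformly in probability, and both assertions follow.
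\end{proof}

\subsection{Construction of an approximating sequence of paths}\label{sub:approx}

Truncating the equation in $z$ would not give small errors, because the energy may concentrate above the truncation level. Instead we alter the Brownian path on a few short intervals.

\begin{prop}\label{prop:approx}
There are paths $X^n$ on $[0,T]$ with $X^n_T=\xi$ and $\E\Err(X^n)\to0$.
\end{prop}
\begin{proof}
Fix $\eps\in(0,1)$. By the usual approximation by cylindrical step processes, there are a uniform grid $(t_i)_{i\le p}$ of $[0,T]$ and data
$$\hat\xi=\Xi(W_{t_1},\dots,W_{t_p}),\qquad\hat g_t=G_i(W_{t_1},\dots,W_{t_i})\quad(t_i<t\le t_{i+1}),$$
such that $\E|\hat\xi-\xi|+\E\int_0^T\|\hat g-g\|dt<\eps$. Here $\Xi$ takes finitely many values in $\Db$, each $G_i$ takes finitely many $L$-Lipschitz values, and all these maps are locally constant outside a closed Lebesgue-null set.

Refine the grid to a mesh $h=T/J$, so small that $(1+\|G\|)h\le\rho_1$ for every value $G$ of the $G_i$. Choose a finite subset $\mathbb A$ of the closed ball of radius $h^{1/4}$ in $\R^m$, and a Borel map $q:\R^m\to\mathbb A$ with $|q(u)-u|\le h^2$ on that ball. We read a word $x\in\mathbb A^j$ as a list of Brownian increments. Substituting its partial sums for $W$ defines a generator $G_x$ for the next interval if $j<J$, and a value $y(x)$ of $\Xi$ if $j=J$.

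By backward induction we attach to each shorter word $x$ a point $y(x)$ and a \emph{move}. A move is a process on $[0,h]$ which goes from $y(x)$ to $y(xu)$ for some random letter $u$.

\emph{Ordinary move.} Suppose that $\{y(xu):u\in\mathbb A\}$ has diameter at most $\rho_1$. Proposition \ref{prop:tube}, with $\tau=0$, gives an exact path for the generator $G_x$ which ends at $y(x\,q(W_h))$. We call its initial value $y(x)$.

\emph{Exceptional move.} Otherwise choose $u_0,u_1$ with $|y(xu_0)-y(xu_1)|>\rho_1$, and a geodesic $\gamma$ from $y(xu_0)$ to $y(xu_1)$. Set $y(x)=\gamma(1/2)$ and $X_t=\gamma(p_t)$, where $p_t=\prob(W^1_h>0\,|\,\cF_t)$. The Lipschitz function $\nabla\delta(\gamma)\cdot\gamma'$ vanishes at the contact times in $(0,1)$, so its derivative vanishes at almost all of them. This gives $\lambda\le\kappa|\gamma'|^2$ a.e. It\^o's formula, which holds for $C^{1,1}$ functions of a real martingale, then shows that $X$ is an exact path for the generator $0$, with drift bounded by $C|Z|^2$. Its expected energy $I=\E\int_0^h|Z|^2dt$ satisfies
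$$\rho_1/2\le\E|X_h-X_0|\le CI+I^{1/2}.$$
So $I$ is bounded below independently of $h$.

Now start from the empty word and perform the moves successively, each with the increments of $W$ on its own interval. We get an exact path $X$ on $[0,T]$ for a generator $\tilde g$ whose seminorm is bounded independently of $h$. Lemma \ref{lem:energy}, applied with $\tilde g$, shows that the number $\nu$ of exceptional moves has expectation bounded independently of $h$.

With probability tending to $1$ as $h\to0$, all the increments of $W$ on the fine grid are at most $h^{1/4}$. On this event the partial sums of the final word differ from $W$ by at most $2\nu h^{1/4}+Th$. Hence, with probability tending to $1$, we have $X_T=\hat\xi$, and $\tilde g=\hat g$ outside a set of times of length $\nu h$. For small $h$ it follows that
$$\E|X_T-\xi|+\E\int_0^T\|\tilde g-g\|\,dt<2\eps .$$
Lemma \ref{lem:energy} now bounds $\E\int|Z|^2dt$ independently of $\eps$. Add a jump to $\xi$ at time $T$. By \eqref{eq:GG} with $K=\eps^{-1/3}$, the result is a path for $g$ with expected error $O(\eps^{1/3})$.
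\end{proof}

\subsection{Compactness results: the support of a Young measure}\label{sub:young}

Let $\mathbb S=[0,T]\times\Db$. A \emph{Young measure} on $\mathbb S$ is a probability $\mu=\mu_\omega\otimes d\prob(\omega)$ on $\Omega\times\mathbb S$. Since $\mathbb S$ is compact, every sequence $(\zeta_n)$ of $\mathbb S$-valued random variables has a subsequence which \emph{converges stably} to a Young measure $\mu$. This means that $\E\varphi(\cdot,\zeta_n)\to\mu(\varphi)$ for all bounded measurable $\varphi$ continuous in the second variable \cite{CRV}. We say that a pair is \emph{supported} by $\mu$ if it belongs a.s.\ to the support of $\mu_\omega$.

\begin{lem}\label{lem:support}
Let $X^n$ be paths on $[0,T]$ with $X^n_T=\xi$ and $\sum_n\E\Err(X^n)<\infty$. Let $\sigma_n\le T$ be stopping times such that $\zeta_n=(\sigma_n,X^n_{\sigma_n})$ converges stably to $\mu$.
\begin{itemize}
\item[(i)] Every supported pair is viable.
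\item[(ii)] For each $\eps>0$ there are supported pairs $(S_i,\eta_i)_{i\le p}$ with $S_1\le\dots\le S_p$ and
$$\mu\bigl\{(\omega,t,y):\ t\le S_i<t+\eps\text{ and }|y-\eta_i|<\eps\text{ for some }i\bigr\}>1-\eps .$$
\end{itemize}
\end{lem}
\begin{proof}
(i) Testing the convergence with the distance to $\{\zeta_n(\omega):n\ge n_0\}$ shows that, a.s., every point of the support of $\mu_\omega$ is a cluster point of $(\zeta_n(\omega))$. Let $\zeta=(S,\eta)$ be supported, and put $H(t,x)=\E(|x-\zeta|\mid\cF_t)$. By \eqref{eq:field}, $H(S,\zeta)=0$. By continuity, $\liminf_nH(\sigma_n,\zeta_n)=0$ a.s.

Given $\eps$ and $n_0$, choose $n_1$ so that, with probability at least $1-\eps$, some $n\in[n_0,n_1]$ satisfies $H(\sigma_n,\zeta_n)<\eps$. Among these indices select the one with the earliest $\sigma_n$, taking the smallest in case of a tie. Put $\sigma=\sigma_n$ and $X=X^n$ on $[\sigma,T]$. If there is no such index, put $\sigma=T$ and $X_T=\xi$. Then $\sigma$ is a stopping time and the selection is $\cF_\sigma$-measurable. So $X$ is a path, and its error is at most $\sum_{n\ge n_0}\Err(X^n)$. By \eqref{eq:field},
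$$\E|(\sigma,X_\sigma)-\zeta|=\E H\bigl(\sigma,(\sigma,X_\sigma)\bigr)\le\eps(1+\operatorname{diam}\mathbb S).$$

(ii) If $\varphi\in C(\mathbb S)$ vanishes at times $\ge t$, then $\varphi(\zeta_n)$ is $\cF_t$-measurable, and so is its weak limit $\mu_\cdot(\varphi)$. By right continuity of the filtration, the restriction of $\mu_\omega$ to $[0,t]\times\Db$ is $\cF_t$-measurable, and the same holds at stopping times.

Cover $\Db$ by finitely many compact subsets of diameter less than $\eps$. Let $B$ be one of them or $\Db$ itself. For rational $q\in(0,1]$, define the stopping time
$$S^{B,q}=\inf\{t:\ \mu_\omega([0,t]\times B)\ge q\}.$$
Where $S=S^{B,q}$ is finite, the support of the restriction of $\mu_\omega$ to $[0,S]\times B$ meets $\{S\}\times B$. Let $(S,\eta^{B,q})$ be the lexicographically smallest point of the intersection; it is $\cF_S$-measurable. The time $S^{\Db,1}$ is always finite. Where $S^{B,q}=\infty$, an event of $\cF_{S^{\Db,1}}$, use $(S^{\Db,1},\eta^{\Db,1})$ instead. We obtain countably many supported pairs.

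For $\mu_\omega$-almost every $(t,y)$ with $y\in B$, we have $\mu_\omega([t,t+\eps/2]\times B)>0$, and then $t\le S^{B,q}\le t+\eps/2$ for some $q$. The whole family therefore gives a set of $\mu$-measure $1$ in (ii). Keep a large enough finite subfamily and rearrange it by increasing times.
\end{proof}

\subsection{A shift of time}\label{sub:advance}

The time $\sigma_n$ may fall just after $S_i$, and $X^n_{\sigma_n}$ may be decided by the noise in between. In that case no supported pair need be close to $\zeta_n$ in probability. We remove this difficulty by running $X^n$ slightly ahead of time.

An \emph{$\eps$-advance} is an adapted absolutely continuous process $v$ with $v(0)=0$, $v'\ge1$ and $\int_0^\infty(v'-1)\,dt\le\eps$. The formula
$$W^v_{v(t)}=\int_0^t\sqrt{v'(s)}\,dW_s$$
defines a Brownian motion $W^v$ for the filtration $(\cF_{v^{-1}(s)})$. For a random element $\Phi$ on $\Omega$ we write $\Phi^v=\Phi(W^v)$, which has the same law as $\Phi$.

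\begin{lem}\label{lem:advance}
The following limits hold as $\eps\to0$, uniformly over $\eps$-advances.
\begin{itemize}
\item[(i)] If $\Phi$ takes values in a separable metric space, then $\Phi^v\to\Phi$ in probability.
\item[(ii)] If $X$ is a path on $[0,\sigma]$, then $\tilde X_t=X^v_{v(t)}$ is a path on $[0,v^{-1}(\sigma^v)]$. We have $\E\Err(\tilde X)\le\E\Err(X)+o(1)$, and $\sup_t|\Theta^{\tilde X}_t-(\Theta^X)^v_{v(t)}|\to0$ in probability. Both limits are uniform over paths with a given bound on $\E\int|Z|^2dt$.
\end{itemize}
\end{lem}
\begin{proof}
Since $(\sqrt{v'}-1)^2\le v'-1$, we have $\E\sup_t|W^v_{v(t)}-W_t|^2\le4m\eps$. Thus $W^v\to W$ locally uniformly in probability. Both processes have law $\prob$, so (i) follows from Lusin's theorem.

For (ii), write $G=g^v_{v(t)}$ and $z=Z^v_{v(t)}$. The integrand of $\tilde X$ is $\tilde Z=\sqrt{v'}z$, and its drift is $v'b^G(\tilde X,z,\alpha^v_{v(t)})$. The quadratic terms scale exactly, so
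$$|v'b^G(y,z,\alpha)-b^G(y,\sqrt{v'}z,\alpha)|\le C(v'-1)(1+\|G\|+|z|).$$
After the substitution $s=v(t)$, the integral of the right side is at most $C\int_0^Th_s(a^v_s+|Z^v_s|)\,ds$, where $0\le h\le1$ and $\int h\le\eps$. Its expectation tends to $0$ by uniform integrability.

It remains to replace $G$ by $g_t$. By \eqref{eq:GG}, it is enough that
$$\E\int_0^T\|g^v_{v(t)}-g_t\|\,dt\to0.$$
This is clear for a bounded continuous function of $(t,\omega)$. It extends to $g$ by density in $L^1$, because $v'\ge1$ and $W^v$ has law $\prob$. Finally, the two clocks differ by at most $\sup_{t\le T}|A_t-A^v_{v(t)}|$, which tends to $0$ by (i).
\end{proof}

\begin{lem}\label{lem:ahead}
Let $0<S_1\le\dots\le S_p\le T$ be stopping times. For every $\eps>0$ there is an $\eps$-advance $v$ such that $\prob\bigl(S_i^v<v(S_i)\text{ for all }i\bigr)>1-\eps$.
\end{lem}
\begin{proof}
The process $H_i(t)=\E((S_i-t)^+\,|\,\cF_t)$ is bounded and continuous, and $H_i(S_i)=0$. Apply Lemma \ref{lem:advance}(i) to its trajectory. For each $\eps'>0$, we find $c>0$ and a stopping time $T_i^0<S_i$ such that
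\begin{equation}\label{eq:H}
\E H_i^v(v(\sigma))\le\eps'
\end{equation}
for all $c$-advances $v$ and all stopping times $\sigma\in[T_i^0,S_i]$.

Set $c_p=\eps/p$ and proceed downward. Given $c_i$, take $c$ and $T_i^0$ corresponding to $\eps'=\eps c_i/(3p)$, and set $c_{i-1}=\min(c_i,c/p)$. Let $T_i=\max_{j\le i}T_j^0$, so that $T_i<S_i$. Choose $h>0$ such that $T_i+h\le S_i$ for all $i$ with probability at least $1-\eps/3$. Define
$$v(t)=t+\sum_{j=1}^pc_j\min\bigl(1,(t-T_j)^+/h\bigr),$$
and let $v_i$ be given by the same formula with the terms $j<i$ only.

We have $v=v_i$ on $[0,T_i]$, hence $W^v=W^{v_i}$ on $[0,v(T_i)]$. The estimate \eqref{eq:H} applies to $v_i$, so
$$\E\bigl(S_i^v-v(T_i)\bigr)^+=\E H_i^v(v(T_i))=\E H_i^{v_i}(v_i(T_i))\le\eps c_i/(3p).$$
By Markov's inequality, outside an event of probability at most $2\eps/3$, we have $S_i^v<v(T_i)+c_i\le v(S_i)$ for all $i$.
\end{proof}

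\subsection{Continuation of a partial solution}\label{sub:step}

Let $\mathcal P_N$ be the set of exact paths $Y$ on intervals $[0,\tau]$ such that $\tau>0$, $\Theta^Y_\tau\le N$ a.s., and $(\tau,Y_\tau)$ is viable. The elements of $\bigcup_N\mathcal P_N$ are called \emph{partial solutions}. We say that $Y$ is \emph{$\eps$-complete} if
$$\prob\bigl(T-\tau+|\xi-Y_\tau|>\eps\bigr)\le\eps .$$
A partial solution $Y'$ on $[0,\tau']$ is an \emph{$\eps$-continuation} of $Y$ if
$$\prob\bigl(\tau'\ge\tau-\eps\text{ and }|Y'_t-Y_t|\le\eps\text{ for all }0\le t\le\tau-\eps\bigr)\ge1-\eps .$$
When continuations are composed, their parameters add.

\begin{prop}\label{prop:step}
Let $\eps\in(0,1)$ and $N\ge1+3M/\eps$. There is $c>0$ with the following property. If $Y\in\mathcal P_N$ is not $\eps$-complete, then for every $\eps'>0$ it has an $\eps'$-continuation $Y'\in\mathcal P_N$ with $\E\Theta^{Y'}_{\tau'}\ge\E\Theta^Y_\tau+c$.
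\end{prop}
\begin{proof}
Let $\rho=\min(\rho_N,r/2,\eps/4)$. Take $X^n$ and $\tau_n$ from Lemma \ref{lem:concat}, with summable expected errors, and set
$$\sigma_n=T\wedge\inf\bigl\{t\ge\tau_n:\ A_t-A_{\tau_n}\ge\rho\ \text{ or }\ |X^n_t-X^n_{\tau_n}|\ge\rho\bigr\}.$$
The jumps of $X^n$ are at most $\Err(X^n)$. Therefore
\begin{equation}\label{eq:close}
\sup_t|X^n_{t\wedge\sigma_n}-Y_t|\le\rho+o(1)\quad\text{in probability.}
\end{equation}
Along a subsequence, $(\sigma_n,X^n_{\sigma_n})$ converges stably to a Young measure $\mu$, and $\mu_\omega$ is carried by the closed set
$$\{(t,y):\ t\ge\tau,\ A_t-A_\tau\le\rho,\ |y-Y_\tau|\le\rho\}.$$
So every supported pair satisfies \eqref{eq:near} almost surely.

\emph{Step 1: the clock of $X^n$ gains a fixed amount.} Let $I_n=\Theta^{X^n}_{\sigma_n}-\Theta^{X^n}_{\tau_n}$. Since $Y$ is not $\eps$-complete, for large $n$ we have $T-\tau_n+|\xi-X^n_{\tau_n}|>2\rho$ with probability at least $\eps$. On this event, one of the two inequalities defining $\sigma_n$ holds at time $\sigma_n$.

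Take $c_1\in(0,\rho)$ small, depending only on $\rho$, $\eps$ and the constants $C$. If in addition $I_n\le c_1$, it is the second inequality that holds, and the drift contributes at most $Cc_1\le\rho/4$. Unless $\Err(X^n)>\rho/4$, the stochastic integral must then reach $\rho/2$ with quadratic variation at most $c_1$. This has probability at most $4c_1/\rho^2\le\eps/3$. Moreover $\prob(\Theta^Y_\tau>N-1)\le\eps/3$, and $\Theta^{X^n}_{\tau_n}\to\Theta^Y_\tau$ in probability. Hence
\begin{equation}\label{eq:gain}
\liminf_n\E\bigl(\Theta^{X^n}_{\sigma_n}\wedge N\bigr)\ge\E\Theta^Y_\tau+c_1\eps/3 .
\end{equation}

\emph{Step 2: landing on the support.} Fix $j\ge1$, and take pairs $(S_i,\eta_i)_{i\le p}$ from Lemma \ref{lem:support}(ii) with parameter $1/j$. Their times are positive, since $S_i\ge\tau$. By Lemmas \ref{lem:ahead} and \ref{lem:advance}(i), there are a $(1/j)$-advance $v$ and a number $h>0$ such that, with probability at least $1-2/j$,
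\begin{equation}\label{eq:ev1}
S_i^v+h<v(S_i)\quad\text{and}\quad|S_i^v-S_i|+|\eta_i^v-\eta_i|<1/j\qquad\text{for all }i .
\end{equation}
With $v$ and $h$ fixed, we choose $n=n_j\ge j$ such that, with probability at least $1-1/j$,
\begin{equation}\label{eq:ev2}
S_i-1/j<\sigma_n<S_i+h\quad\text{and}\quad|X^n_{\sigma_n}-\eta_i|<1/j\qquad\text{for some }i .
\end{equation}
This is possible by stable convergence, because these inequalities define a set with open sections whose $\mu$-measure exceeds $1-1/j$.

Let $\tilde X^j$ be the advance by $v$ of the restriction of $X^n$ to $[0,\sigma_n]$. It ends at time $\sigma^j=v^{-1}(\sigma_n^v)$. Combine \eqref{eq:ev1} with \eqref{eq:ev2} evaluated at $W^v$. With probability at least $1-3/j$, some $i$ satisfies
\begin{equation}\label{eq:ev3}
\sigma^j\le S_i\le\sigma^j+3/j,\qquad|\tilde X^j_{\sigma^j}-\eta_i|\le2/j .
\end{equation}
Let $(S^j,\eta^j)$ be $(S_i,\eta_i)$ for the first such $i$, and $(S_p,\eta_p)$ if there is none. Condition \eqref{eq:ev3} is $\cF_{S_i}$-measurable and the $S_i$ increase with $i$, so this is a pair. It is supported. It therefore satisfies \eqref{eq:near}, and it is viable by Lemma \ref{lem:support}(i).

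\emph{Step 3: correction.} Proposition \ref{prop:tube} gives an exact path $Y^j$ on $[0,S^j]$ ending at $\eta^j$. By Lemmas \ref{lem:energy} and \ref{lem:advance}(ii), $\E\Err(\tilde X^j)\to0$. By \eqref{eq:close} and Lemma \ref{lem:advance}(i), $\prob(\sup|\tilde X^j-Y|>r)\to0$. With \eqref{eq:ev3}, Lemma \ref{lem:stab} shows that
\begin{equation}\label{eq:follow}
Y^j-\tilde X^j\to0,\qquad\Theta^{Y^j}-\Theta^{\tilde X^j}\to0\qquad\text{uniformly in probability.}
\end{equation}
Stop $Y^j$ at $\tau^j=S^j\wedge\inf\{t:\Theta^{Y^j}_t\ge N\}$. By Lemma \ref{lem:concat}, the stopped path belongs to $\mathcal P_N$. By \eqref{eq:follow} and Lemma \ref{lem:advance}(ii),
$$\E\Theta^{Y^j}_{\tau^j}=\E\bigl(\Theta^{X^{n_j}}_{\sigma_{n_j}}\wedge N\bigr)+o(1).$$
So \eqref{eq:gain} gives the required gain for large $j$, with $c=c_1\eps/4$.

Finally, $X^n$ and its clock agree with $Y$ and its clock before $\tau\wedge\tau_n$. By Lemma \ref{lem:advance} and \eqref{eq:follow}, the unstopped $Y^j$ and its clock converge in probability to $Y$ and $\Theta^Y$, uniformly on $[0,\tau-\eps']$. On that interval $\Theta^Y\le N-\eps'$, and $S^j\ge\tau$. Hence $\prob(\tau^j\ge\tau-\eps')\to1$, and for large $j$ the stopped path is an $\eps'$-continuation of $Y$.
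\end{proof}

\begin{cor}\label{cor:complete}
For all $\eps,\eps'\in(0,1)$, every partial solution has an $\eps$-complete $\eps'$-continuation.
\end{cor}
\begin{proof}
Choose $N\ge1+3M/\eps$ such that the path lies in $\mathcal P_N$. Apply Proposition \ref{prop:step} repeatedly, with parameter $\eps'c/N$, as long as the path is not $\eps$-complete. The expected clock stays below $N$, so there are at most $N/c$ steps.
\end{proof}

\subsection{Proof of the main result}\label{sub:proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
We first need one partial solution. Transfer the problem to $[1,T+1]$, using the increments of $W$ after time $1$, and put $g=0$ on $[0,1]$. It is enough to solve this new problem on $[0,T+1]$. Indeed, its data do not depend on $W|_{[0,1]}$. By Fubini's theorem, freezing almost any value of $W|_{[0,1]}$ turns the restriction of a solution to $[1,T+1]$ into a solution of the original problem, with the stated integrability.

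The paths of Proposition \ref{prop:approx}, once transferred, start at time $1$ from deterministic points. If $y_0$ is a cluster point of these, then $(1,y_0)$ is viable, and the constant $y_0$ on $[0,1]$ is a partial solution. We write $T$ again for the new horizon.

By Corollary \ref{cor:complete}, we can choose inductively partial solutions $Y^j$ on $[0,\tau_j]$ and numbers $0<\eps_j\le\eps_{j-1}/2$ as follows. The path $Y^j$ is $2^{-j}$-complete. The number $\eps_j$ is so small that, with $t_j=(\tau_j-2\eps_j)^+$,
$$\prob\bigl(|Y^j_{t_j}-Y^j_{\tau_j}|>2^{-j}\bigr)\le2^{-j}.$$
The path $Y^{j+1}$ is an $\eps_j$-continuation of $Y^j$. By the Borel--Cantelli lemma, almost surely $t_j\to T$ and $Y^j$ converges locally uniformly on $[0,T)$ to a continuous adapted process $Y$. Also $|Y-Y^j|\le2\eps_j$ on $[0,t_j]$ for large $j$, so that
\begin{equation}\label{eq:end}
Y_{t_j}\to\xi\quad\text{a.s.}
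\end{equation}

By Lemma \ref{lem:energy}, the drifts of the $Y^j$ are bounded in $L^1$ and their integrands $Z^j$ are bounded in $L^2$. It\^o's formula for $|Y^j-Y^l|^2$ therefore shows that $\int_0^t|Z^j-Z^l|^2ds\to0$ in probability for each $t<T$. Along a subsequence, $Z^j\to Z$ a.s.\ in $L^2([0,t])$ for every $t<T$. By Fatou's lemma, $\E\int_0^T|Z|^2ds\le M$. Suitable convex combinations of the tails of $(\alpha^j)$ converge a.e.\ to some $\alpha$. Since $b_t$ is affine in $\alpha$, we obtain on $[0,T)$
$$dY=b_t(Y,Z,\alpha)\,dt+Z\,dW,\qquad\alpha\,\delta(Y)=0 .$$
Both integrals converge at time $T$. Hence $Y_{T-}$ exists, and it equals $\xi$ by \eqref{eq:end}. Thus $Y$ is an exact path on $[0,T]$ ending at $\xi$.
\end{proof}

\section{Star-shaped domains, martingales with prescribed limit}\label{sect:cor}

\begin{cor}\label{cor:star}
Let $\Gamma=0$ and let $g$ satisfy $(H_1)$. Assume either that $D$ is star-shaped, or that some convex $C^1$ function $\varphi$ satisfies $\nabla\varphi\cdot\nn>0$ on $\partial D$. Then \eqref{eq:main} has a solution for every $\Db$-valued terminal condition.
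\end{cor}

The second case contains the weakly star-shaped domains of \cite{CNR}.

\begin{proof}
For $(H_2)$, take $\psi(y)=|y-y_0|^2$ if $D$ is star-shaped about $y_0$. In the second case, mollify $\varphi$ and add a small multiple of $|y|^2$.

Condition $(H_3)$ is classical, see \cite{ABB}; we recall the argument for a $C^{1,1}$ boundary. Let $\gamma$ be a shortest curve in $\Db$ between two points, with constant speed $\ell$. A short chord of length $c$ stays within $O(c^2)$ of $\Db$, where the projection onto $\Db$ is $(1+O(c^2))$-Lipschitz. For $c=|\gamma(s+h)-\gamma(s-h)|$, minimality gives $2\ell h\le c(1+Cc^2)$. By the parallelogram law,
$$|\gamma(s+h)+\gamma(s-h)-2\gamma(s)|^2\le4\ell^2h^2-c^2=O(h^4).$$
So $\gamma$ is $C^{1,1}$. It minimizes $\int|\gamma'|^2$, and inward variations give $\gamma''=\lambda\nn(\gamma)$, with $\lambda\ge0$ vanishing off the boundary.
\end{proof}

A \emph{$\Gamma$-martingale} is a continuous semimartingale $Y$ such that $dY=-\frac12\Gamma(Y)[Z]\,dt+Z\,dW$.

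\begin{cor}[Darling's conjecture]\label{cor:darling}
Let $\Gamma$ be locally Lipschitz. Let $\varphi\in C^2(\R^d)$ be convex, assume that $B=\{\varphi\le0\}$ is compact, and that $\Hess\varphi$ is positive definite on $B$. Then every $\cF_T$-measurable $\xi\in B$ is the terminal value of a $B$-valued $\Gamma$-martingale with $\E\int_0^T|Z|^2dt<\infty$.
\end{cor}
\begin{proof}
If $\min\varphi=0$, then $B$ is a point. Otherwise $D=\{\varphi<0\}$ has a $C^2$ boundary, and $(H_2)$ holds with $\psi=\varphi$.

We check $(H_3)$ by a degree argument, with an estimate in the style of Hartman \cite{Ha}. Fix two endpoints in $D$. For $s\in[0,1]$, let $\gamma$ be a $B$-valued solution of $\gamma''+s\Gamma(\gamma)(\gamma',\gamma')=0$ joining them, and put $u=\varphi\circ\gamma$. Then
$$u''=(1-s)D^2\varphi(\gamma',\gamma')+s\Hess\varphi(\gamma',\gamma')\ge|\gamma''|/C .$$
So $u$ is convex, $\gamma$ stays in $D$, and $\int_0^1|u'|\le C$. Averaging the inequality $|\gamma'(t)-\gamma'(t')|\le C|u'(t)-u'(t')|$ over $t'$ shows that $\gamma$ has length at most $C$. Since $|\gamma''|\le C|\gamma'|^2$, Gronwall's lemma gives $|\gamma'|\le C$.

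Hence, for every $s$, no solution lies on the boundary of the bounded open set $\{\gamma\in C^1:\varphi\circ\gamma<0,\ |\gamma'|<C+1\}$. The Leray--Schauder degree of the associated integral equation is $1$ for $s=0$, so there is a solution for $s=1$. Endpoints in $\partial D$ are reached by a limit, since the bound on $\gamma'$ is uniform.

Theorem \ref{theo:main} with $g=0$ now gives a solution $(Y,Z,k)$. The bounded nonpositive submartingale $\varphi(Y)$ stays at $0$ once $Y$ has reached $\partial D$. Its increasing part dominates $\int|\nabla\varphi(Y)|\,dk$. Therefore $k=0$.
\end{proof}

\begin{cor}\label{cor:curv}
Let $\mathcal M$ be a complete connected Riemannian manifold carrying a smooth exhaustion function with positive definite Hessian. Every bounded $\cF_T$-measurable $\xi\in\mathcal M$ is the terminal value of a bounded $\mathcal M$-valued martingale. This holds in particular if $\mathcal M$ is complete, noncompact and has positive sectional curvature.
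\end{cor}
\begin{proof}
The exhaustion function $\varphi$ has a single critical point, a nondegenerate minimum, so $\mathcal M$ is diffeomorphic to $\R^d$. Take for $D$ a large sublevel set. Minimizing geodesics between points of $\Db$ stay in $\Db$, so $(H_2)$ and $(H_3)$ hold, and $k=0$ as above. In positive curvature, the existence of $\varphi$ is a theorem of Greene and Wu \cite{GW}.
\end{proof}

\section{A domain in which existence fails}\label{sect:counter}

Let $D\subset\R^3$ be the set of points at distance less than $1$ from the hemisphere $\{|y|=2,\ y_3\ge0\}$. It is homeomorphic to a ball. Its boundary is $C^{1,1}$, and consists of the upper hemispheres of radii $1$ and $3$ and the lower half of a torus. On the torus we have $\nn_3\le0$ and $y\cdot\nn=(|y|^2-3)/2$.

\begin{theo}\label{theo:counter}
For this domain, with $\Gamma=0$, $m=1$ and $T=1$, there are a terminal value $\xi\in\Db$ and a bounded generator $g$, independent of $(y,z)$, such that \eqref{eq:main} has no solution.
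\end{theo}

Conditions $(H_1)$ and $(H_3)$ hold here, so $(H_2)$ cannot be dropped from Theorem \ref{theo:main}. As in Tsirelson's equation, the construction has infinitely many stages accumulating at time $0$.

\begin{proof}
For $j\ge0$, set $t_j=2^{-j}$, $s_j=3\cdot2^{-j-2}$, $\beta_j=2^{-j-4}$ and $\epsilon_j=\operatorname{sign}(W_{s_j}-W_{t_{j+1}})$. Let $u_j=e_1$ for even $j$ and $u_j=e_2$ for odd $j$. Define the unit vectors
$$p_j=\epsilon_j\cos\beta_j\,u_j+\sin\beta_j\,e_3,\qquad q_j=\epsilon_j\cos\beta_j\,u_j+\sin\beta_j\,p_{j+1}.$$
On $[s_j,t_j]$, let $y_t$ run at constant speed along the short great-circle arc from $q_j$ to $p_j$. This curve is $\cF_{s_j}$-measurable, its speed is at most $1/2$, and its third coordinate is at least $h_j=\sin\beta_j\sin\beta_{j+1}>0$. Put $g_t=-\dot y_t$ on these intervals, $g_t=0$ elsewhere, and $\xi=p_0$.

Suppose that $(Y,Z,k)$ is a solution. We have $|g|\le1/2$, and $y\cdot\nn\ge0$ on $\partial D\cap\{|y|\ge2\}$. So the cube of $(|Y_t|-2-(1-t)/2)^+$ is a bounded submartingale, and it vanishes at time $1$. Thus $|Y|\le5/2$. In particular $\nn_3(Y)\le0$ whenever $Y\in\partial D$.

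We prove by induction that $Y_{t_j}=p_j$. This contradicts the continuity of $Y$ at $0$, since $p_j\cdot p_{j+1}\to0$. Assume that $Y_{t_j}=p_j$.

\emph{The interval $[s_j,t_j]$.} The difference $\Delta=Y-y$ satisfies $d\Delta=\nn(Y)dk+Z\,dW$. Its third coordinate is a bounded supermartingale ending at $0$, so it is nonnegative. Hence $Y$ meets $\partial D$ only on the inner hemisphere, where $\nn(Y)=-Y$. With $\Lambda_t=\exp(k_t-k_{s_j})$, the process $\Lambda\Delta+\int_{s_j}^\cdot y\,d\Lambda$ is then a local martingale. Its third coordinate is at least $h_j(\Lambda-1)\ge0$, which gives $\E\Lambda_{t_j}<\infty$. So it is a martingale, and
$$\Lambda_t\Delta_t=\E\Bigl(\int_t^{t_j}y_s\,d\Lambda_s\Bigm|\cF_t\Bigr).$$
Since $y_s\cdot y_t\ge0$, we get $\Delta\cdot y\ge0$, and therefore $|Y|^2\ge1+|\Delta|^2$. So $dk$ is carried by $\{\Delta=0\}$, and $|\Delta|^2$ is a submartingale ending at $0$. Thus $Y_{s_j}=q_j$.

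\emph{The interval $[t_{j+1},s_j]$.} In the same way the third coordinate of $Y$ is at least $h_j$, and $\Lambda Y$ is a martingale, where now $\Lambda_t=\exp(k_t-k_{t_{j+1}})$. Hence $Y$ stays in the plane sector spanned by the two vectors $\pm\cos\beta_j\,u_j+\sin\beta_j\,p_{j+1}$. The reflection acts only when $|Y|=1$, so $(|Y|-1)^3$ is a nonnegative submartingale ending at $0$. Therefore
$$Y=\sin\phi\;u_j+\cos\phi\;p_{j+1},\qquad|\phi|\le\pi/2-\beta_j .$$
The drift of $Y$ is radial, so It\^o's formula shows that $\phi$ is a bounded martingale. It ends at $\epsilon_j(\pi/2-\beta_j)$, and $\epsilon_j$ is a fair sign independent of $\cF_{t_{j+1}}$. Hence $\phi_{t_{j+1}}=0$, that is, $Y_{t_{j+1}}=p_{j+1}$.
\end{proof}

\end{document}
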